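\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\B{{\mathcal B}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\U{{\mathcal U}}
\def\one{{\mathbf 1}}
\def\ac{{\rm ac}}

\begin{document}

\title{Linear response of equilibrium states for interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary smooth one-parameter family through a mixing
multimodal interval map. We show that if the measure of maximal entropy, or
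the equilibrium state of a smooth hyperbolic potential, is singular, then it
is differentiable in the parameter at every nearby parameter outside a set of
Hausdorff dimension less than one. No growth, recurrence or transversality
condition is imposed. For the potentials $-t\log|Df|$ we find the value of $t$
at which differentiability is lost. At almost every non-renormalisable
stochastic quadratic map, linear response holds for $0\le t<t_c$ and fails for
$t_c<t<1$. Here $P(t_c)=(1-t_c/2)\lambda$, where $P$ is the pressure and
$\lambda$ is the Lyapunov exponent of the absolutely continuous invariant
measure.
\end{abstract}

\maketitle

\section{Introduction}

A small change in the law of a chaotic system alters its individual orbits
completely, and a basic task of ergodic theory is to say what happens to their
statistics. Given a family of maps $(f_s)_s$, each with a distinguished
invariant measure $\mu_s$, one asks how regular the function
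\[
s\mapsto\int\psi~d\mu_s
\]
is for a smooth observable $\psi$. Continuity is known as \emph{statistical
stability} \cite{AV}, and differentiability as \emph{linear response}. In this
paper the $f_s$ are smooth maps of an interval $I$ with critical points, and
the $\mu_s$ are equilibrium states.

For an ergodic invariant probability measure $\mu$ of $f$, let $h_\mu$ be its
entropy and $\lambda(\mu):=\int\log|Df|~d\mu$ its Lyapunov exponent. For
$t\in[0,1]$ and a continuous function $\phi$, the \emph{pressure} of the
potential $\phi-t\log|Df|$ is
\[
P(f,t,\phi):=\sup\left\{h_\mu+\int\phi~d\mu-t\lambda(\mu):
\mu\text{ is ergodic and }\lambda(\mu)\ge0\right\}.
\]
The condition $\lambda(\mu)\ge0$ only excludes attracting cycles \cite{Pr,RL}.
A measure attaining the supremum is an \emph{equilibrium state}. When
$\phi=0$, these measures lead from the measure of maximal entropy at $t=0$ to
the absolutely continuous invariant probability measure (acip), if there is
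one, at $t=1$. For their existence and uniqueness see \cite{HK,BK,BT,IT}.

Freitas and Todd \cite{FT} proved statistical stability for $t$ close to $1$,
within classes of maps with uniform growth along the critical orbits. Dobbs
and Todd \cite{DT} later obtained it without growth conditions wherever the
pressure is positive. As \cite{FT} points out, in uniformly hyperbolic systems
one has differentiability and not only continuity, see \cite{Ru,Co}. For maps
with critical points, most work on this question concerns the acip. It has
linear response along families which stay in one topological class \cite{BS1},
but in families with bifurcations the known results are H\"older bounds and
counterexamples \cite{Th,BBS}. See \cite{Ba} for a survey.

We show that equilibrium states far from the acip behave very differently.
They have linear response at almost every parameter, although the family may
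bifurcate at that parameter and pass through periodic windows arbitrarily
close to it. We also locate the transition between the two kinds of behaviour.

\subsection{Statement of results}

Let $I=[0,1]$, and let $\H$ be the set of $C^\infty$ maps of $I$ into its
interior whose critical points are interior and non-degenerate. A
\emph{family} is a $C^\infty$ map $(s,x)\mapsto f_s(x)$, defined for $s$ near
$0$, with $f_s\in\H$. Let $\F$ be the set of maps $f\in\H$ which are mixing in
the following sense: there is an interval $\Omega$ such that every interval
$J\subset I$ has $f^n(J)=\Omega$ for all large $n$. Intervals are understood to
have positive length. We only ever assume that $f_0\in\F$. The other maps in
the family may be renormalisable or have attracting cycles.

For $t\in[0,1)$ and $\phi\in C^1(I)$, we call $(t,\phi)$ \emph{hyperbolic} for
$f$ if
\[
P(f,t,\phi)>\max\left\{\int\phi~d\mu:\mu\text{ is an invariant probability}\right\}.
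\]
For $t=0$ this holds whenever $\sup\phi-\inf\phi<h_{\rm top}(f)$. For $\phi=0$
it means that the pressure is positive. If $(t,\phi)$ is hyperbolic for
$f_0\in\F$, then $f_s$ has a unique equilibrium state for all small $s$, see
Proposition~\ref{prop:gap}. Once $t$ and $\phi$ are fixed, we denote it by
$\mu_s$ and write $P(s):=P(f_s,t,\phi)$ and $\mu_s(\psi):=\int\psi~d\mu_s$.

A function $u$ is \emph{$C^\alpha$ at $s_0$} if
$u(s)=Q(s)+O(|s-s_0|^\alpha)$ for some polynomial $Q$. Here $s$ ranges over a
full neighbourhood of $s_0$. For $\alpha>1$ this implies differentiability in
the ordinary sense, which is stronger than differentiability along a subset in
the sense of Whitney.

\begin{maintheorem}\label{thm:ae}
Let $(f_s)_s$ be a family with $f_0\in\F$, let $t=0$ and let $\phi\in C^2(I)$.
Suppose that $(0,\phi)$ is hyperbolic for $f_0$ and that $\mu_0$ is not
absolutely continuous. Then there are $\kappa>0$, a neighbourhood $V$ of $0$
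and a set $E\subset V$ of Hausdorff dimension at most $1-\kappa$ such that,
for every $\psi\in C^2(I)$, the functions $P(s)$ and $\mu_s(\psi)$ are
$C^{1+\kappa}$ at every point of $V\setminus E$. If $\phi=0$, then
$P(s)=h_{\rm top}(f_s)$ has derivative zero at these points.
\end{maintheorem}

In the quadratic family the measure of maximal entropy is singular except at
the Chebyshev map \cite{DM}. For tent maps, by contrast, it is the acip, and
its response is in general not Lipschitz on any set of positive measure
\cite{LS}.

We turn to the potentials $-t\log|Df|$, so $\phi=0$ in the remaining theorems.
Let $\F_e$ be the set of maps $f\in\F$ with negative Schwarzian derivative
such that
\[
\lambda(v):=\lim_{n\to\infty}\frac1n\log|Df^n(v)|
\]
exists and is positive for every critical value $v$. For such a map put
\begin{equation}\label{eq:alpha}
\lambda:=\max_v\lambda(v),\qquad
\alpha=\alpha(t):=\frac{P(f,t,0)}{\lambda}+\frac t2 .
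\end{equation}

\begin{maintheorem}\label{thm:upper}
Let $(f_s)_s$ be a family with $f_0\in\F_e$, and let $t\in[0,1)$ have
$P(f_0,t,0)>0$. Then for every $\psi\in C^\infty(I)$ and every
$\alpha'<\alpha$, the functions $P(s)$ and $\mu_s(\psi)$ are $C^{\alpha'}$ at
$0$.
\end{maintheorem}

A unimodal family with $f_0\in\F_e$, critical point $c$ and critical value $v$
is \emph{transversal} if
\[
\mathcal J:=\sum_{k\ge0}\frac{\partial_sf_s(f_0^k(c))|_{s=0}}{Df_0^k(v)}\neq0 .
\]

\begin{maintheorem}\label{thm:lower}
Let $(f_s)_s$ be a transversal unimodal family with $f_0\in\F_e$, and let
$t\in(0,1)$ be such that $1-t/2<\alpha<1$. Then $P(s)$ is not $C^{\alpha'}$ at
$0$ for any $\alpha'>\alpha$. The same holds for $\mu_s(\psi)$ whenever
$\psi\in C^\infty(I)$ and the Birkhoff averages of $\psi$ along the critical
orbit converge to a limit other than $\mu_0(\psi)$.
\end{maintheorem}

Together these two theorems determine the transition in the quadratic family
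$x\mapsto a-x^2$. Each map is restricted to a trapping interval, which is
rescaled to $I$.

\begin{maintheorem}\label{thm:quad}
For Lebesgue almost every $a\in(1,2)$ such that $f(x)=a-x^2$ is
non-renormalisable and has no attracting cycle, the following holds. Let
$\mu_\ac$ be the acip of $f$ and $\lambda=\lambda(\mu_\ac)$. The equation
\[
P(f,t_c,0)=\left(1-\frac{t_c}2\right)\lambda
\]
has a unique solution $t_c\in(0,1)$, and:
\begin{itemize}
\item[(a)] If $0\le t<t_c$, then the pressure of $-t\log|Df|$, and the
integral of any smooth $\psi$ against the equilibrium state, are
differentiable in the parameter at $a$.
\item[(b)] If $t_c<t<1$, then the pressure has pointwise H\"older exponent
exactly $\alpha(t)\in(\frac12,1)$ at $a$. So does the integral of every smooth
$\psi$ outside a hyperplane, namely every $\psi$ whose integrals against the
equilibrium state and against $\mu_\ac$ differ.
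\end{itemize}
\end{maintheorem}

The closest earlier results concern the two ends of the range of $t$. At
$t=0$, Dobbs and Mihalache \cite{DM} proved that the topological entropy of
the quadratic family has H\"older exponent
$h_{\rm top}/\lambda=\alpha(0)$ at almost every non-regular parameter, and
derivative zero almost everywhere. The entropy depends only on the kneading
data, whereas an equilibrium state also depends on the positions of the orbits
which carry it. At $t=1$, Baladi, Benedicks and Schnellmann \cite{BBS} found
the exponent $\frac12=\alpha(1)$ for the acip, up to logarithms and along a
Cantor set of parameters. To our knowledge, differentiability of an
equilibrium state was not previously known at typical parameters where the
dynamics on its support bifurcates.

\subsection{Structure of the paper}

In Section~\ref{sec:gap} we give a short proof of a uniform spectral gap near
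a map in $\F$. It lets us compute the pressure to within a power of $\eps$
from orbits of length $O(\log(1/\eps))$. Section~\ref{sec:ae} proves
Theorem~\ref{thm:ae}. The main point is that the bifurcations, counted with
their weights, form a measure on parameter space which inherits the
singularity of $\mu_0$. Yomdin's theory controls the orbits which do not
bifurcate, and takes the place of expansion estimates. In
Section~\ref{sec:hole} we prove Theorem~\ref{thm:upper} by removing a
neighbourhood of the critical set of radius about $|s|^{1/2}$. What remains
varies smoothly, and what is removed has mass at most about $|s|^\alpha$. In
Section~\ref{sec:lower} we identify this mass with a fractional integral of
the conformal measure, which gives Theorem~\ref{thm:lower}.
Theorem~\ref{thm:quad} is deduced in Section~\ref{sec:quad}.

We write $S_n\phi$ for Birkhoff sums, $|A|$ for Lebesgue measure and
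$x\asymp y$ if $x/y$ is bounded away from $0$ and $\infty$. The proofs involve
a small constant $\eta>0$ and a scale $\eps\to0$. We write $x\lesssim y$ if
$x\le\eps^{-C\eta}y$ for all small $\eps$, with $C$ independent of $\eta$, and
$x\approx y$ if $x\lesssim y\lesssim x$. Multiplicative constants may depend
on $\eta$, but constants in exponents do not.

\section{Equilibrium states for nearby maps}\label{sec:gap}

For $0<\sigma<1$, let $\B_\sigma$ be the completion of the space of complex
measures with continuous density in the norm
\[
\|\nu\|_\sigma:=\sup\{|\nu(J)|/|J|^\sigma:J\subset I\text{ an interval}\}.
\]
Its elements are the additive functions of intervals with
$|\nu(J)|=o(|J|^\sigma)$ uniformly as $|J|\to0$. If $u$ has bounded variation,
integration by parts defines $\nu(u)$, and multiplication by $u$ is bounded on
$\B_\sigma$. For real $\nu$ and an interval $U$ we also use the one-sided
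quantities
\[
[\nu]_U:=\sup_{J\subset U}\max\{\nu(J),0\}/|J|^\sigma,\qquad[\nu]:=[\nu]_I .
\]
Writing $u\ge0$ as the integral of the indicators of its superlevel sets gives
\begin{equation}\label{eq:layer}
\nu(u\one_J)\le(\inf\nolimits_Ju+{\rm Var}_Ju)\,|J|^\sigma[\nu]_J .
\end{equation}

Given $(g,t,\phi)$, put $w:=e^\phi|Dg|^{-t}$ and
$\L u(y):=\sum_{g(x)=y}w(x)u(x)$. We work with the dual operator, defined by
$\M\nu(u)=\nu(\L u)$. On densities it acts by
$\M(p\,dx)=e^\phi|Dg|^{1-t}\,p\circ g\,dx$. The existence and uniqueness in
the next proposition are known in much greater generality, see \cite{HK,IT,DT}.
What we need is the uniform estimate in (a).

\begin{proposition}\label{prop:gap}
Let $(t_0,\phi_0)$ be hyperbolic for $f\in\F$. There are
$t_0<\sigma'<\sigma<1$, constants $C,\Delta,\kappa_0>0$ and a neighbourhood
$\U$ of $(f,t_0,\phi_0)$ in $\H\times[0,\sigma')\times C^1(I)$, with the $C^2$
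topology on $\H$, such that the following hold for $(g,t,\phi)\in\U$.
\begin{itemize}
\item[(a)] Let $\rho:=e^{P(g,t,\phi)}$. There are a probability measure
$m\in\B_\sigma$ and a positive functional $\ell$, both of norm at most $C$,
such that $\ell(m)=1$, $\ell(dx)\ge1/C$ and
\[
\|\rho^{-n}\M^n\nu-\ell(\nu)m\|_\sigma\le Ce^{-\Delta n}\|\nu\|_\sigma .
\]
\item[(b)] There is a unique equilibrium state, given by
$\mu(\psi)=\ell(\psi m)$. The function $\xi\mapsto P(g,t,\phi+\xi\psi)$ has a
uniformly bounded holomorphic extension to a disc depending only on
$\|\psi\|_{C^1}$, and its derivative at $0$ is $\mu(\psi)$.
\item[(c)] The number $\rho$ is continuous on $\U$. Replacing $f$ by $g$
changes $\rho$, and $m\in\B_{\sigma'}$, by at most
$C\|g-f\|_{C^2}^{\kappa_0}$.
\item[(d)] At $(f,t_0,\phi_0)$, every interval has positive $m$-measure, and
$\ell(\nu)\ge\nu(\Omega)/C$ for all positive $\nu\in\B_\sigma$.
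\end{itemize}
\end{proposition}

By standard perturbation theory, the estimate in (a) persists for all
operators close to $\M$ in norm, with $\rho$, $m$ and $\ell$ holomorphic
functions of the operator.

\begin{proof}
\emph{Step 1: quasi-compactness.} By hyperbolicity we can choose
$\sigma>t_0$ and $\vartheta<e^{P(f,t_0,\phi_0)}$ such that
$\sup e^{S_n\phi_0}|Df^n|^{\sigma-t_0}<\vartheta^n$ for all large $n$. Fix such
an $n$ and any $\sigma'\in(t_0,\sigma)$. If $J$ contains no critical point,
\eqref{eq:layer} gives
\[
\M\nu(J)\le(\inf\nolimits_Jw+{\rm Var}_Jw)\,|g(J)|^\sigma[\nu]_{g(J)} .
\]
If $J$ is within $\delta$ of a critical point, cut it at the distances
$2^{-k}$ from that point. The $k$th piece contributes at most
$C2^{kt}(2^{-k}|J|)^\sigma[\nu]_{g(J)}$, so
\begin{equation}\label{eq:crit}
[\M\nu]_J\le C\delta^{\sigma-t}[\nu]_{g(J)} .
\end{equation}
Thus $\M$ is uniformly bounded on $\B_\sigma$, and likewise on $\B_{\sigma'}$.
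Moreover, for $x\in J$,
\[
[\M\nu]_J\le\left(e^{\phi_0(x)}|Df(x)|^{\sigma-t_0}+o(1)\right)[\nu]_{g(J)},
\]
uniformly as $|J|\to0$ and $\U$ shrinks. Iterating, we find $r>0$ with
\begin{equation}\label{eq:short}
\M^n\nu(J)\le\vartheta^n[\nu]\,|J|^\sigma\qquad\text{whenever }|J|\le r .
\end{equation}
Applying this to the real parts of the multiples of $\nu$ gives
\[
\|\M^n\nu\|_\sigma\le\vartheta^n\|\nu\|_\sigma+C\|\nu\|_{\sigma'} .
\]
The inclusion $\B_\sigma\subset\B_{\sigma'}$ is compact, so the essential
spectral radius is at most $\vartheta$ by \cite{He}.

Until Step 4, let $\rho$ denote the spectral radius. An ergodic measure $\mu$
of positive entropy is approximated, in entropy, in Lyapunov exponent and in
the weak$^*$ topology, by expanding invariant Cantor sets \cite{Ge}. On such a
set, $(k,r')$-separated points have disjoint neighbourhoods which $g^k$ maps
onto intervals of definite length with bounded distortion. Hence
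\begin{equation}\label{eq:katok}
\log\rho\ge\limsup_{k\to\infty}\frac1k\log\int e^{S_k\phi}|Dg^k|^{1-t}dx
\ge h_\mu+\int\phi~d\mu-t\lambda(\mu).
\end{equation}
By hyperbolicity, measures of zero entropy do not affect $P(f,t_0,\phi_0)$.
So at the base point $\rho\ge e^{P(f,t_0,\phi_0)}>\vartheta$.

\emph{Step 2: the peripheral spectrum at the base point.} Since
$|\M^k(p\,dx)|\le\|p\|_\infty\M^k(dx)$, the function $(z-\M)^{-1}dx$ has a pole
at $z=\rho$. Its leading coefficient is a positive eigenvector $m$, which we
normalise to be a probability. Put $\K:=\rho^{-n}\M^n$ and
$q:=(\vartheta/\rho)^n<1$. For any interval $J$ and large $k$, the function
$\L^{kn}\one_J$ is positive on $\Omega$ and zero elsewhere. Taking $J=I$ gives
$m(\Omega)>0$, and then $m(J)>0$ for every $J$.

For real $\nu$ and $|J|>r$ we therefore have $\K\nu(J)\le C[\nu]m(J)$. With
\eqref{eq:short} this gives $[\K\nu-C[\nu]m]\le q[\nu]$, and by induction
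\begin{equation}\label{eq:dom}
\K^k\nu(J)\le C_0[\nu]\,m(J)+q^k[\nu]\,|J|^\sigma\qquad\text{for all }J,k .
\end{equation}
The same argument applies to any non-zero positive fixed vector of $\K$ in
place of $m$. In particular, every such vector dominates a positive multiple
of $m$.

By \eqref{eq:dom}, the powers of $\K$ are bounded, and every eigenvector whose
eigenvalue $\rho\omega$ has modulus $\rho$ is of the form $um$ with $u$
bounded. Then $u\circ f=\omega u$ almost everywhere. Each $u^jm$ is an
eigenvector with eigenvalue $\rho\omega^j$, so $\omega$ is a root of unity.
Replacing $n$ by a multiple, we may assume that $u\circ f^n=u$. For every
Borel set $A$, the measure $\one_{\{u\in A\}}m$ is now fixed by $\K$, so it
either vanishes or dominates a positive multiple of $m$. Hence $u$ is
constant. Thus $\rho$ is a simple eigenvalue and the rest of the spectrum has
smaller modulus.

For (d), note that \eqref{eq:dom} gives $\ell(\nu)\le C_0[\nu]$. Let $\nu\ge0$
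with $\nu(\Omega)=1$. Choose $r'$ with $m(J)\le|J|^\sigma/(2C_0)$ for
$|J|\le r'$, and $k$ with $f^k(J)=\Omega$ for $|J|\ge r'$. These longer
intervals have $\M^k\nu(J)\ge(\inf w)^k=:1/C$. So
$[m-C\M^k\nu]\le1/(2C_0)$, whence $1-C\rho^k\ell(\nu)\le\frac12$.

\emph{Step 3: perturbation.} Smoothing $\nu$ at a scale $r'$ changes it by
$O((r')^{\sigma-\sigma'}\|\nu\|_\sigma)$ in $\B_{\sigma'}$, and yields a density
$p$ with $\|p\|_{C^1}\le C(r')^{-2}\|\nu\|_\sigma$. For two triples at distance
$\eps$, the densities of $\M(p\,dx)$ differ by at most
$C\eps^{1-\sigma}\|p\|_{C^1}$. So $\M$ is a H\"older function of $(g,t,\phi)$,
as an operator from $\B_\sigma$ to $\B_{\sigma'}$. In view of Step 1, the
theorem of Keller and Liverani \cite{KL1} applies. It says that the spectral
gap is uniform, and that the leading eigenvalue and its projection are
H\"older in the same sense. This proves (a) and (c), apart from the value of
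$\rho$.

\emph{Step 4: the equilibrium state.} Since $\M(\psi m)=\rho\,\psi\circ g\,m$,
the formula $\mu(\psi):=\ell(\psi m)$ defines a mixing invariant probability.
As $\|um\|_\sigma\le C\|u\|_\infty$, the functions $\rho^{-k}\L^k1$ converge in
$L^1(m)$ to a density $p$ of $\mu$. So $\mu$ has no atoms, and
$\lambda(\mu)\ge0$. Its Jacobian is $\rho\,p\circ g/(wp)$, and Rokhlin's
inequality gives
\[
h_\mu\ge\log\rho-\int\phi~d\mu+t\lambda(\mu).
\]
Thus $P(g,t,\phi)\ge\log\rho$. If $\U$ is small, the integral of $\phi$
against any $g$-invariant probability is less than $\log\rho$. Together with
\eqref{eq:katok}, this gives $P(g,t,\phi)=\log\rho$, and $\mu$ is an
equilibrium state. The operator for $\phi+\xi\psi$ is $e^{\xi\psi}\M$. So the
pressure is holomorphic in $\xi$, with derivative $\ell(\psi m)$ at $0$. Any
equilibrium state $\mu'$ satisfies
$P(g,t,\phi+\xi\psi)\ge P(g,t,\phi)+\xi\mu'(\psi)$ for real $\xi$, and
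therefore equals $\mu$.
\end{proof}

We end this section with two elementary lemmas. The first turns approximation
at each scale into pointwise regularity. The second transfers estimates from
the pressure to the equilibrium state.

\begin{lemma}\label{lem:camp}
Suppose that for all small $\eps=2^{-k}$ the function $u$ is within
$C\eps^\alpha$ of a polynomial of degree at most $K$ on
$[s_0-\eps,s_0+\eps]$. Then $u$ is $C^{\alpha'}$ at $s_0$ for every
$\alpha'<\alpha$.
\end{lemma}

\begin{proof}
The coefficients of $(s-s_0)^i$ in consecutive polynomials differ by
$O(\eps^{\alpha-i})$. So they converge at this rate if $i<\alpha$, and are
$O(\eps^{\alpha'-i})$ otherwise. Let $Q$ have the limiting coefficients of
order $i<\alpha$.
\end{proof}

\begin{lemma}\label{lem:xi}
Let $u$ be holomorphic on $\{|\xi|<\xi_0\}$, with values in a Banach space.
Suppose that $\|u\|\le\eps^{-A}$ on this disc and $\|u\|\le\eps^a$ on
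$[-\xi_1,\xi_1]$, where $0\le a\le A$. Then for every $\eta>0$ we have
$\|u'(0)\|\le C\eps^{a-\eta}$, with $C=C(A,\xi_0,\xi_1,\eta)$.
\end{lemma}

\begin{proof}
On $[-\eps^\eta,\eps^\eta]$, the function $u$ is within $C\eps^A$ of its Taylor
polynomial of degree $\lceil2A/\eta\rceil$. Apply Markov's inequality for
polynomials.
\end{proof}

\begin{remark}\label{rem:xi}
Suppose that on a parameter interval $P(f_s,t,\phi+\xi\psi)$ is within
$\eps^a$ of a polynomial in $s$ of degree $K$, for each real
$|\xi|\le\xi_1$. Up to a constant factor in the error, we may take the
polynomial which interpolates at $K+1$ equally spaced points, and this is
holomorphic in $\xi$. Lemma~\ref{lem:xi} and Proposition~\ref{prop:gap}(b)
then show that $\mu_s(\psi)$ is within $C\eps^{a-\eta}$ of a polynomial of
degree $K$.
\end{remark}

\section{Typical parameters in an arbitrary family}\label{sec:ae}

In this section we assume the hypotheses of Theorem~\ref{thm:ae}. Adding a
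constant to $\phi$, we may suppose that $P(0)=0$. Let
\[
F(x,s):=(f_s(x),s),\qquad W_k(x,s):=\exp\sum_{j<k}\phi(f_s^j(x)),
\]
and extend $F$ smoothly to a compact surface. Let $V$ be a small compact
interval around $0$. By hyperbolicity, $W_k\le Ce^{-\kappa_1k}$ on $I\times V$
for some $\kappa_1>0$. Fix $\Lambda\ge\max\{\Delta,\|\phi\|_\infty\}$ such that
$W_k$, $F^k$ and their first two derivatives are $O(e^{\Lambda k})$.

Write $d_k(z,z'):=\max_{j\le k}|F^j(z)-F^j(z')|$. A \emph{$k$-cell} is a
subset of $I\times V$ of $d_k$-diameter at most $\delta$, and its
\emph{weight} is the supremum of $W_k$ on it. Let $\N_k(X)$ be the infimum of
the total weights of covers of $X$ by $k$-cells. A \emph{$k$-itinerary} of
$(x,s)$ is a sequence of closed monotonicity intervals of $f_s$ containing
$x,\dots,f_s^{k-1}(x)$, the intervals being labelled from left to right. A
\emph{curve} is a function $a(s)$ which is either constant or a critical point
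of $f_s$.

Given $\eta>0$, fix an integer $r\ge2+20/\eta$. If $\delta$, and then $V$, are
small enough, the following hold.
\begin{itemize}
\item[(Y1)] Every set of $d_k$-diameter at most $3\delta$ is covered by the
images of at most $Ce^{\eta k}$ \emph{charts} $\Theta$, defined on $[0,1]^2$,
such that the derivatives of orders $1,\dots,r$ of $F^j\circ\Theta$ are
bounded by $1$ for all $j\le k$. For any curve $a$, the parameters with
$(a(s),s)$ in such a set are covered by $Ce^{\eta k}$ intervals, on each of
which the maps $s\mapsto F^j(a(s),s)$ obey the same bounds after an affine
rescaling to $[0,1]$.
\item[(Y2)] On a set of $d_k$-diameter at most $3\delta$, $W_k$ varies by a
factor of at most $e^{\eta k}$. Also $|P(s)|\le\eta/2$ on $V$, and
$\N_k(I\times V)\le Ce^{\eta k}$.
\item[(Y3)] The points of a $k$-cell have at most $Ce^{\eta k}$
$k$-itineraries in all.
\end{itemize}
Here (Y1) is Yomdin's reparametrisation theorem \cite{Yo,Gr}. See \cite{Bu}
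for this form, and \cite{BCS} for affine reparametrisations of curves. The
last part of (Y2) follows from the variational principle, since each ergodic
measure of $F$ lives on one fibre. Property (Y3) holds because no critical
point of $f_0$ is periodic, so visits to a small neighbourhood of a given
critical point are far apart in time.

Two consequences will be used. First, a set of $d_k$-diameter $3\delta$ is
covered by $Ce^{\eta k}$ $k$-cells. Second, distinct preimages of a point have
distinct itineraries, so
\begin{equation}\label{eq:preim}
\sum_{f_s^k(x)=y}W_k(x,s)\le Ce^{2\eta k}.
\end{equation}

The following lemma is the only place where the singularity of $\mu_0$ is
used.

\begin{lemma}\label{lem:phase}
There is $\kappa_2>0$ such that the following holds if $\eta$ is small. For
$s\in V$ and $k\ge1$ there is a union $A\subset I$ of at most
$Ce^{3\Lambda k}$ intervals with
\[
|A|\le Ce^{-\kappa_2k}\qquad\text{and}\qquad
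\N_k((I\setminus A)\times\{s\})\le Ce^{-\kappa_2k}.
\]
\end{lemma}

\begin{proof}
Fix a small $t>0$. By Proposition~\ref{prop:gap}, for some ergodic $\mu'$,
\[
P(f_0,t,(1-t)\phi)=(1-t)\left(h_{\mu'}+\int\phi~d\mu'\right)
+t\left(h_{\mu'}-\lambda(\mu')\right).
\]
Both terms are non-positive, the second by Ruelle's inequality. If both
vanished, we would have $\mu'=\mu_0$ and $h_{\mu_0}=\lambda(\mu_0)>0$, so
$\mu_0$ would be absolutely continuous by \cite{Le}. Hence this pressure is
negative, and it remains so for $f_s$.

Put $q_j(x):=W_j(x,s)|Df_s^j(x)|$, which is the density of $\M_s^j(dx)$. The
measure $\rho_s^jq_j^{-t}m_s$ is the image of $m_s$ under the $j$th power of
the operator for $(f_s,t,(1-t)\phi)$. So
$\int q_j^{-t}dm_s\le Ce^{-2\kappa'j}$ for some $\kappa'>0$, and therefore
$m_s\{q_j\le e^{\kappa'j}\}\le Ce^{-\kappa'j}$.

Let $j:=\lfloor\gamma k\rfloor$, with $\gamma>0$ small. Cut $I$ into equal
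intervals of length about $e^{-3\Lambda j}$, and let $A$ be the union of those
which meet $\{q_j>e^{\kappa'j}\}$. The Lipschitz constant of $q_j$ is
$O(e^{2\Lambda j})$, so $q_j\ge e^{\kappa'j}/2$ on $A$ for large $j$. Since
$\int q_j\,dx\le C\rho_s^j$, we get
\[
|A|\le Ce^{(\eta-\kappa')j}\qquad\text{and}\qquad
m_s(I\setminus A)\le Ce^{-\kappa'j}.
\]

Now cut $I\setminus A$ at the preimages under $f_s^i$, $0\le i\le k$, of a
random translate of $\delta\Z$. The pieces are $k$-cells. The expected sum of
$W_i$ over the cut points of order $i$ is
$\delta^{-1}\int_{I\setminus A}q_i\,dx$. Estimating the weight of each piece
at an endpoint, we obtain
\[
\N_k((I\setminus A)\times\{s\})\le Ce^{\eta k}\Big(e^{3\Lambda j-\kappa_1k}
+\sum_{i\le k}e^{-\kappa_1(k-i)}\int_{I\setminus A}q_i\,dx\Big).
\]
By Proposition~\ref{prop:gap}(a), the last integral is at most
\[
Ce^{\eta i}\min\{1,\ m_s(I\setminus A)+e^{3\Lambda j-\Delta i}\}.
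\]
Use the first bound for $i<k/2$ and the second for $i\ge k/2$. The lemma
follows if $\gamma$, and then $\eta$, are small.
\end{proof}

For small dyadic $\eps$, let $\T$ be the set of intervals $T\subset V$ of
length $\eps$ with endpoints in $\eps\Z/4$. Put
\[
n:=\left\lceil\frac2\Delta\log\frac1\eps\right\rceil,\qquad
k_0:=\left\lfloor\frac1{2\Lambda}\log\frac1\eps\right\rfloor .
\]
All the estimates below also hold with $n+1$ in place of $n$. For a curve $a$
let $a_k(s):=f_s^k(a(s))$, and define a measure on $V$ by
\[
d\nu_{a,k}:=W_k(a(s),s)\,|a_k'(s)|\,ds .
\]
We next transfer the singularity from phase space to these measures.

\begin{lemma}\label{lem:param}
There is $\theta\in(0,\frac14)$ such that the following holds if $\eta$ is
small. For every curve $a$, all but $\eps^{-1+\theta}$ of the intervals
$T\in\T$ satisfy $\nu_{a,k}(T)\le\eps^{1+\theta}$ for all $k_0\le k\le n$.
\end{lemma}

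\begin{proof}
Let $k_1:=\lfloor k_0/2\rfloor$ and $k_2:=\lfloor\gamma k_0\rfloor$, where
$\gamma\le\frac1{10}$ is so small that $2\Lambda k_2\le\kappa_1k_1$. By (Y1)
and (Y2), we can partition $V$ into intervals $J$ such that the graphs of $a$
over them are $k_1$-cells of total weight $\lesssim1$. We can also require
that $z_J$, the function $a_{k_1}|_J$ rescaled to $[0,1]$, has $r$ derivatives
bounded by $1$.

Cutting at the multiples of $e^{-2\Lambda k_2}$ adds at most
$Ce^{2\Lambda k_2-\kappa_1k_1}\le C$ to the total weight. After cutting each
interval into $\lceil\eps^{-\eta}\rceil$ equal parts, we may assume that $z_J$
is within $\eps^2$ of a polynomial of degree less than $r$ in the $C^1$ norm.
Each weight is at least $e^{-\Lambda k_1}$, so there are
$\lesssim e^{\Lambda k_1}$ intervals $J$.

Put $\omega:=e^{-\kappa_2k_2/2}$. Using the polynomial, split $J$ into at most
$2r$ intervals, each of which is either \emph{slow}, with
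$|z_J'|\le2\omega$, or \emph{fast}, with $|z_J'|\ge\omega/2$. Pick
$s_J\in J$, and let $A_J$ be given by Lemma~\ref{lem:phase} for $s_J$ and
$k_2$. Let $B$ be the set of parameters $s$ which lie in a fast part of some
$J$ and have $a_{k_1}(s)\in A_J$. Then $|B\cap J|\le C\omega|J|$, and $B$ has
$\lesssim e^{\Lambda k_1+3\Lambda k_2}\le\eps^{-1/2}$ components. So $B$ meets
$\lesssim\omega/\eps+\eps^{-1/2}$ intervals of $\T$.

The set $X_J:=a_{k_1}(J\setminus B)$ lies in the union of $I\setminus A_J$ and
$2r$ intervals of length $2\omega$. Each of the latter stays shorter than
$\delta$ for $\Lambda^{-1}\log(1/\omega)-C$ iterates, during which $W$ decays
exponentially. Hence $\N_{k_2}(X_J\times\{s_J\})\lesssim\eps^{\kappa'}$ for
some $\kappa'\in(0,\frac12)$, which we may take to satisfy
$\omega\le\eps^{\kappa'}$. Since $|J|e^{\Lambda k_2}\to0$, replacing
$\{s_J\}$ by $J$ turns $k_2$-cells into sets of $d_{k_2}$-diameter at most
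$3\delta$. So $\N_{k_2}(X_J\times J)\lesssim\eps^{\kappa'}$.

Let $k_0\le k\le n$. Concatenate these covers with a cover of $I\times V$ for
the remaining $k-k_1-k_2$ iterates. This shows that the graph of $a$ over
$V\setminus B$ has $\N_k\lesssim\eps^{\kappa'}$. By (Y1), it follows that
$\nu_{a,k}(V\setminus B)\lesssim\eps^{\kappa'}$. So among the intervals $T$
disjoint from $B$, only $\lesssim\eps^{\kappa'-1-\theta}$ have
$\nu_{a,k}(T)>\eps^{1+\theta}$. Take $\theta:=\kappa'/3$.
\end{proof}

Choose $\tau\asymp\eps^{\theta/2}$ with $1/\tau$ an integer. The \emph{marked
curves} are the critical points and the constants in $\tau\Z\cap I$. Given
$T\in\T$ and $y\in I$, a \emph{regular branch} is a continuous map
$b=(x_0,\dots,x_n):T\to I^{n+1}$ with $x_{j+1}(s)=f_s(x_j(s))$ and
$x_n\equiv y$, such that no $x_j$ with $j<n$ meets a marked curve. Each $x_j$
is then smooth and has oscillation at most $\tau$.

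Let $W_b:=\sup_TW_n(x_0(s),s)$. Since $n\tau\to0$, the weight $W_n$ is
comparable to $W_b$ along the whole branch. Put
\[
o_b:=\max_j\int_T|x_j'|\,ds,\qquad e_b:=\max_j\sup_T|x_j-\bar x_j|,
\]
where $\bar x_j$ is the affine function which agrees with $x_j$ on
$\partial T$. A regular branch may pass extremely close to a critical point,
and we have no bound on its derivatives. Nevertheless it is nearly affine on
average.

\begin{lemma}\label{lem:branch}
With $b$ ranging over the regular branches for $T$ and $y$,
\[
\sum_{T\in\T}\int_I\sum_bW_bo_b~dy\lesssim1\qquad\text{and}\qquad
\sum_{T\in\T}\int_I\sum_bW_be_b~dy\lesssim\tau .
\]
\end{lemma}

\begin{proof}
It suffices to treat one index $j$. Regard $y=f_s^n(x)$, $x_j=f_s^j(x)$ and
$s$ as functions on $I\times V$. By the coarea formula, the variation of a
function $z$ along the level curves of $y$, integrated over $y$, equals
$\iint|dy\wedge dz|$. Cover $I\times V$ by $n$-cells as in (Y2), and cover each
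cell by charts as in (Y1). Give each chart the weight of its cell. The total
weight is $\lesssim1$. In each chart $\iint|dy\wedge dx_j|\le2$, and this
proves the first estimate.

For the second, let $\zeta:=\eps x_j'/\tau$. We claim that on a regular branch
\begin{equation}\label{eq:chord}
\sup_T|x_j-\bar x_j|\le\tau\min\left\{1,\int_{T\cap\{|\zeta|\le2\}}|\zeta'|\,ds\right\}.
\end{equation}
This is clear if $|\zeta|\le2$ throughout $T$. Otherwise the integral is at
least $1$, because $|\zeta|\le1$ somewhere by the mean value theorem.

Cut the domain of each chart into squares of side about $\eps^\eta$. The total
weight of all the squares is still $\lesssim1$. On each square the functions
$y$, $s$ and $x_j$ are within $C\eps^{20}$, in the $C^2$ norm, of polynomials
of degree less than $r$. A tilde will indicate a quantity computed from these
polynomials. In the chart, $x_j'=J_1/J_2$, where $J_1$ and $J_2$ are the
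Jacobians of $(y,x_j)$ and $(y,s)$. Call a point of the square
\emph{degenerate} if $|\tilde J_2|<\eps$.

At the non-degenerate points, $|d\zeta|\le C\eps^{-2}$, and $\zeta$ is within
$\eps^{10}$ of the rational function $\tilde\zeta$ in the $C^1$ norm.
Integrating over these points gives
\[
\iint_{|\zeta|\le2}|dy\wedge d\zeta|\le
1+\iint_{|\tilde\zeta|\le3}|d\tilde y\wedge d\tilde\zeta|\le C,
\]
since by B\'ezout's theorem the number of regular preimages of a point under
$(\tilde y,\tilde\zeta)$ is bounded in terms of $r$. By \eqref{eq:chord}, the
branches which are covered by non-degenerate points contribute
$\lesssim\tau$.

The image of the degenerate set of a square under $(\tilde y,\tilde s)$ has
area at most $\eps$. It is a bounded semi-algebraic set of bounded complexity,
so its $2\eps$-neighbourhood has area $O(\eps)$, see \cite{YC}. Hence, if $X$
is the image of the degenerate set under $(y,s)$,
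\[
\sum_{T\in\T}\big|\{y:(\{y\}\times T)\cap X\neq\emptyset\}\big|\le C .
\]
For given $T$ and $y$, distinct regular branches have distinct itineraries, so
by (Y3) only $\lesssim1$ of them pass through a given cell. By
\eqref{eq:chord}, the remaining branches also contribute $\lesssim\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
Call $T\in\T$ \emph{good} if, for both $n$ and $n+1$, it satisfies the
conclusion of Lemma~\ref{lem:param} for every marked curve, and
\[
\int_I\sum_bW_bo_b~dy\le\eps^{1-\theta/4},\qquad
\int_I\sum_bW_be_b~dy\le\eps^{1+\theta/4}.
\]
By Lemmas~\ref{lem:param} and \ref{lem:branch}, only
$\lesssim\eps^{-1+\theta/4}$ intervals are not good.

Fix a good $T$ and a potential $\phi'$ with $\|\phi'-\phi\|_{C^2}\le\eta$. Let
$Y$ be the complement in $I$ of the sets $a_k(T)$, for $a$ marked and $k<k_0$.
Then $|I\setminus Y|\le Ck_0\eps^{1/2}/\tau\to0$. Since
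$\|\one_{I\setminus Y}dx\|_\sigma\le|I\setminus Y|^{1-\sigma}$, the number
$\ell(\one_Ydx)$ is bounded away from zero. Put
\[
Z_n(s):=\int_Y\sum_{f_s^n(x)=y}e^{S_n\phi'(x)}dy=\M^n(\one_Ydx)(I).
\]
By Proposition~\ref{prop:gap}(a), $Z_n\approx1$ and
\begin{equation}\label{eq:ratio}
P(f_s,0,\phi')=\log Z_{n+1}(s)-\log Z_n(s)+O(\eps^2).
\end{equation}

Let $s\in T$ and $y\in Y$, and suppose that a preimage $x$ of $y$ does not lie
on a regular branch. Continue its orbit in the parameter, keeping $y$ fixed,
until it first meets a marked curve. This gives $s^*\in T$ and $x^*$ with
$f_{s^*}^j(x^*)=a(s^*)$ and $a_{n-j}(s^*)=y$. The definition of $Y$ forces
$n-j\ge k_0$. The itinerary is unchanged along the way, and the weight changes
by a bounded factor. By (Y3), only $\lesssim1$ preimages $x$ lead to the same
$(x^*,s^*)$. Sum over $x^*$ using \eqref{eq:preim}, then sum over $s^*$ and
integrate over $y$. The contribution of these preimages to $Z_n(s)$ is
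\[
\lesssim\sum_{a\text{ marked}}\ \sum_{k=k_0}^n\nu_{a,k}(T)
\lesssim\eps^{1+\theta/2}.
\]

Along a regular branch, $e^{S_n\phi'}$ has oscillation $\lesssim W_bo_b$. By
Taylor's formula, its distance from its affine interpolant is
$\lesssim W_b(e_b+\tau o_b)$. Therefore $Z_n$ has oscillation
$\lesssim\eps^{1-\theta/4}$ on $T$, and its distance from an affine function
is $\lesssim\eps^{1+\theta/4}$. The latter bound then also holds for
$\log Z_n$ and, by \eqref{eq:ratio}, for $P(f_s,0,\phi')$. By
Remark~\ref{rem:xi} it holds for $\mu_s(\psi)$.

Now fix $\eta$ small, and put $\kappa:=\theta/8$. Let $E$ consist of
$\partial V$ and the parameters which lie in an interval that is not good for
infinitely many $\eps$. Then $E$ has Hausdorff dimension at most $1-\kappa$.
Any other parameter lies in the middle half of a good interval for every small
$\eps$, so Lemma~\ref{lem:camp} applies. If $\phi'=\phi$ is constant, then the
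regular branches contribute a constant to $Z_n$. In that case $P$ has
oscillation $\lesssim\eps^{1+\theta/2}$ on good intervals, and its derivative
vanishes on $V\setminus E$.
\end{proof}

\section{Removing a neighbourhood of the critical set}\label{sec:hole}

In this section and the next, $f:=f_0\in\F_e$, and $t\in[0,1)$ has
$P:=P(f,t,0)>0$. We fix $\psi\in C^\infty(I)$ and use the potentials
$\phi=\xi\psi$, where $\xi$ is real and $\|\xi\psi\|_{C^1}\le\eta$. All
estimates are uniform in $\xi$, which is usually omitted from the notation.
For $k=O(\log(1/\eps))$ we have $e^{S_k\phi}\approx1$.

Let $\delta$ be small and put
\[
\eps:=\delta^{2+\eta},\qquad
n:=\left\lceil\frac{2\alpha+2}\Delta\log\frac1\delta\right\rceil .
\]
We only consider $|s|\le\eps$. Fix a smooth even function $\chi:\R\to[0,1]$
which is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Put
\[
\chi_s:=\chi(Df_s/\delta),\qquad U_s:=\{|Df_s|\le3\delta\},\qquad
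\hat\M_s:=(1-\chi_s)\M_s .
\]
By \eqref{eq:crit}, $\|\hat\M_s-\M_s\|\le C\delta^{\sigma-t}$. So $\hat\M_s$
satisfies the estimate of Proposition~\ref{prop:gap}(a), with data
$\hat\rho_s$, $\hat m_s$ and $\hat\ell_s$. As in \cite{KL2}, computing
$\hat\ell_s(\hat\M_sm_s)$ in two ways gives
\begin{equation}\label{eq:hole}
\frac{\hat\rho_s}{\rho_s}=1-b(s),\qquad\text{where}\quad
b(s):=\frac{\hat\ell_s(\chi_sm_s)}{\hat\ell_s(m_s)} .
\end{equation}
We will show that $\log\hat\rho_s$ is nearly a polynomial and that $b(s)$ is
small.

Since $\lambda(v)$ exists, $\frac1k\log|Df(f^k(v))|\to0$. So the critical
orbits approach the critical set at most subexponentially fast. This gives the
usual binding estimate of \cite{BC}.

\begin{lemma}\label{lem:bind}
Let $v$ be a critical value of $f$, let $r$ be small and suppose that
$re^{(\lambda(v)+\eta)N}\le1$. If $|s|\le r$ and $|x-v|\le r$, then for
$k\le N$,
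\[
|f_s^k(x)-f^k(v)|\le Cr|Df^k(v)|,\qquad
\left|\log\frac{Df_s^k(x)}{Df^k(v)}\right|\le Cre^{(\lambda(v)+\eta/2)k}.
\]
Consequently $m_s(U_s)\lesssim\delta^{2\alpha}$.
\end{lemma}

\begin{proof}
Let $r_k:=|f_s^k(x)-f^k(v)|$ and $p_k:=|Df(f^k(v))|$. Then
\[
r_{k+1}\le p_kr_k(1+Cr_k/p_k)+Cr .
\]
We have $\sum_k|Df^k(v)|^{-1}<\infty$ and
$|Df^k(v)|/p_k\le Ce^{(\lambda(v)+\eta/2)k}$. Both inequalities follow by
induction, since $re^{(\lambda(v)+\eta/2)N}\to0$ as $r\to0$.

For the last statement, consider the component of $U_s$ whose image is near
$v$. Take $r=C\delta^2$ and $N$ maximal. Then
$D:=|Df^N(v)|\approx\delta^{-2}$ and
$\rho_s^{-N}\approx\delta^{2P/\lambda(v)}$. We use
$m_s=\rho_s^{-N-1}\M_s^{N+1}m_s$ and $\|m_s\|_\sigma\le C$. They show that the
points at distance about $2^{-i}\delta$ from the critical point have measure
\[
\lesssim\rho_s^{-N}(2^{-i}\delta D)^{-t}(4^{-i}\delta^2D)^\sigma
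\lesssim\delta^{2P/\lambda(v)+t}\,2^{-i(2\sigma-t)} .
\]
Now sum over $i$.
\end{proof}

We also need the expansion theorem of Shen \cite{Sh}. It applies to $C^3$ maps
with non-flat critical points, only repelling periodic points, and
$\sum_k|Df^k(v)|^{-1}<\infty$ for each critical value $v$. Maps in $\F_e$
qualify, since by negative Schwarzian a non-repelling cycle would attract an
interval. For quadratic critical points and deterministic perturbations, the
theorem gives $C>0$ such that, for small $\delta$ and $|s|\le\delta^2/C$,
\begin{equation}\label{eq:shen}
|Df_s(f_s^j(x))|\ge\delta/2\text{ for all }j<k\quad\Longrightarrow\quad
|Df_s^k(x)|\ge\delta/C .
\end{equation}

Fix a smooth function $u:I\to[0,1]$ which is $1$ near $\Omega$ and $0$ near
$\partial I$. Define
\[
H_s(y):=\sum_{f_s^n(x)=y}u(x)\prod_{j<n}\big((1-\chi_s)w_s\big)(f_s^j(x)),
\qquad Z_n(s):=\int_IH_s\,dy .
\]
Thus $\nu(H_s)=(\hat\M_s^n\nu)(u)$. By Proposition~\ref{prop:gap}(c), there is
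$\kappa_3\in(0,\kappa_0)$ such that $\hat\rho_s^{\,n}/\rho_0^n$,
$\hat\ell_s(m_s)$ and $\hat m_s(u)/m_0(u)$ are all $1+O(\delta^{\kappa_3})$. It
follows that $Z_n\asymp\rho_0^n$, and that
\begin{align}
\log\hat\rho_s&=\log Z_{n+1}(s)-\log Z_n(s)+O(\delta^{2\alpha+2}),
\label{eq:hatrho}\\
b(s)&=\frac{1+O(\delta^{\kappa_3})}{\rho_0^n\,m_0(u)}\int\chi_sH_s~dm_s
+O(\delta^{2\alpha+2}).\label{eq:b}
\end{align}

\begin{lemma}\label{lem:H}
\begin{itemize}
\item[(a)] On $[-\eps,\eps]$, the function $\log\hat\rho_s$ is within
$C\delta^{2\alpha+2}$ of a polynomial whose degree is bounded independently of
$\delta$.
\item[(b)] If $c$ is a critical point of $f$ and $|y-c|\le\delta^\eta$, then
\[
H_s(y)\lesssim\rho_0^n\qquad\text{and}\qquad
|H_s(y)-H_0(c)|\lesssim\rho_0^n\left(|s|\delta^{-2}+|y-c|\right).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider an orbit $x_0,\dots,x_n=y$ with $|Df_s(x_j)|\ge\delta/2$ for $j<n$,
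and continue it in $s$ with $y$ fixed. Then
\begin{equation}\label{eq:speed}
x_j'=-\sum_{k=j}^{n-1}\frac{\partial_sf_s(x_k)}{Df_s^{k-j+1}(x_j)} .
\end{equation}
We claim that for every $i\ge1$,
\[
|\partial_s^ix_j|\le n^{C_i}\delta^{1-2i}\qquad\text{and}\qquad
\big|\partial_s^i\log|Df_s(x_j)|\big|\le n^{C_i}\delta^{-2i}.
\]
For $i=1$, the first bound follows from \eqref{eq:shen}. The first bound up to
order $i$ implies the second up to order $i$, by the chain rule. The second up
to order $i$ implies the first for $i+1$, by differentiating
\eqref{eq:speed}. This proves the claim.

Since $n^C\eps\delta^{-2}\to0$, an orbit which contributes to $H_s(y)$
continues over all of $[-\eps,\eps]$, with almost constant position and almost
constant $\prod w_s(x_j)$. Let $I'$ be a compact interval in the interior of
$I$ which is a neighbourhood of the support of $u$. We conclude that for
$i\ge0$,
\begin{equation}\label{eq:Hder}
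|\partial_s^iH_s(y)|\le n^{C_i}\delta^{-2i}\,\L_0^n\one_{I'}(y).
\end{equation}
Integrating gives $|\partial_s^i\log Z_n|\le n^{C_i}\delta^{-2i}$, with new
constants, and similarly for $n+1$. As $\eps\delta^{-2}=\delta^\eta$, part (a)
follows from \eqref{eq:hatrho} and Taylor's formula.

For (b), note that the ball $B(c,2\delta^\eta)$ contains no critical value of
$f^n$, by subexponential recurrence. A component of its preimage which meets
$I'$ cannot reach $\partial I$, since its image would then be $\Omega$. So the
corresponding inverse branches of $f,\dots,f^n$ are defined on the whole ball.
By the Koebe principle \cite{MS}, on $B(c,\delta^\eta)$ their derivatives, and
the logarithmic derivatives of their derivatives, are $O(\delta^{-\eta})$.
Hence on this smaller ball
\begin{equation}\label{eq:dens}
\L_0^n\one_{I'}\lesssim\int_I\L_0^n1~dx\le C\rho_0^n ,
\end{equation}
and $|\partial_yH_0|\lesssim\rho_0^n$. Together with \eqref{eq:Hder}, this
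proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By \eqref{eq:b} and Lemmas~\ref{lem:bind} and \ref{lem:H}(b), we have
$b(s)\lesssim\delta^{2\alpha}$. By \eqref{eq:hole} and Lemma~\ref{lem:H}(a),
the distance on $[-\eps,\eps]$ from $P(f_s,t,\xi\psi)=\log\rho_s$ to a
polynomial of bounded degree is $\lesssim\eps^\alpha$. The same holds for
$\mu_s(\psi)$ by Remark~\ref{rem:xi}. Since $\eta$ is arbitrary,
Lemma~\ref{lem:camp} completes the proof.
\end{proof}

\begin{remark}
When $\alpha>1$, the proof also gives a formula for the response. The
derivative of the pressure is the limit, as $\delta\to0$, of
$\partial_s\log(Z_{n+1}/Z_n)$ at $s=\xi=0$. The derivative of $\mu_s(\psi)$ is
the limit of $\partial_\xi\partial_s\log(Z_{n+1}/Z_n)$. By \eqref{eq:speed},
both limits depend on the family only through $f_0$ and, linearly, through
$\partial_sf_s|_{s=0}$.
\end{remark}

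\section{Failure of linear response}\label{sec:lower}

We now assume the hypotheses of Theorem~\ref{thm:lower}, and keep the notation
of Section~\ref{sec:hole}. Put
\[
\beta:=t/2,\qquad d:=t+P/\lambda=\alpha+\beta .
\]
The assumption on $\alpha$ says that $1<d<1+\beta$. Fix
$\alpha'\in(\alpha,1)$. Choose $0<\gamma<\min\{\kappa_3,\alpha'-\alpha\}$, put
$\theta:=\gamma(d-1)/4$, and take $\eta$ much smaller than $\theta$.

We write $m^\xi$ for the measure $m_0$ when its dependence on $\xi$ matters.
Unimodal Collet--Eckmann maps have exponential shrinking of components
\cite{NS,RL}. This implies that an interval $J$ is mapped onto $\Omega$ within
$C\log(2/|J|)$ iterates. As $w$ is bounded below, we get
$m^\xi(J)\ge(|J|/2)^C$. Now let $J$ have $v$ as an endpoint, with
$\delta^3\le|J|\le C\delta^2$. By Lemma~\ref{lem:bind}, some iterate maps $J$
with bounded distortion onto an interval of length $\approx1$, and hence of
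measure $\approx1$. It follows that
\begin{equation}\label{eq:dim}
m^\xi(J)\approx|J|^d .
\end{equation}

Choose $N$ so that, with $D:=|Df^N(v)|$,
\[
R:=\frac{\delta^2D}{2|D^2f(c)|}\approx\delta^\gamma .
\]
Let $c_s$ be the critical point of $f_s$ and put $y_s:=f_s^{N+1}(c_s)$. We
assume that $f_s^{N+1}(U_s)$ lies to the right of $y_s$, the other case being
symmetric. By Lemma~\ref{lem:bind},
$\partial_sy_s=Df^N(v)(\mathcal J+o(1))$. So the rescaled displacement
\[
y=y(s):=(y_s-y_0)/R
\]
satisfies $|y|\asymp|s|\delta^{-2}$, and takes every value in
$[0,\delta^\eta/C]$.

Define a measure $\nu_\xi$ on $[-4,4]$, and its fractional integral, by
\[
d\nu_\xi(x):=A_\xi\,\chi(\sqrt{|x|})~dm^\xi(y_0+Rx),\qquad
G_\xi(y):=\int_{x>y}(x-y)^{-\beta}d\nu_\xi(x),
\]
where
\[
A_\xi:=\frac{2H_0(c)}{\rho_0^n\,m_0(u)}\,
\rho_0^{-N-1}e^{S_{N+1}\phi(c)}(\delta D)^{-t}.
\]
These quantities are holomorphic in $\xi$ on a fixed disc, where they are
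bounded by a fixed power of $1/\delta$.

\begin{lemma}\label{lem:G}
We have $\nu_\xi([0,r])\approx\delta^{2\alpha}r^d$ for
$\delta^{1/2}\le r\le4$. Moreover $G_\xi(0)\lesssim\delta^{2\alpha}$, and for
$|s|\le\eps$ with $y=y(s)\ge0$,
\[
\big|\log\rho_s-\log\rho_0-G_\xi(y)+G_\xi(0)\big|
\lesssim\delta^{2\alpha}(y+\delta^{\gamma/2}).
\]
\end{lemma}

\begin{proof}
We first show that $H_0(c)\approx\rho_0^n$. It is enough to prove the lower
bound for $\xi=0$. Let $B:=B(c,\delta^\gamma)\subset\Omega$. By
Proposition~\ref{prop:gap}(d),
\[
\rho_0^{-n}\int_BH_0~dy=\ell_0(\one_Bdx)\,m_0(u)+O(\delta^{\kappa_3})\ge|B|/C .
\]
By Lemma~\ref{lem:H}(b), the oscillation of $\rho_0^{-n}H_0$ on $B$ tends to
zero, and the lower bound follows. Therefore
$A_\xi\approx D^{-d}\delta^{-t}\approx\delta^{2\alpha}R^{-d}$. Mapping
\eqref{eq:dim} forward by $f^N$ gives
$m^\xi([y_0,y_0+Rr])\approx(Rr)^d$ for $\delta^{1/2}\le r\le5$. This proves
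the first statement.

For $x\in U_s$ put $z:=(f_s^{N+1}(x)-y_s)/R$. By Lemma~\ref{lem:bind}, the
following identities hold up to factors $1+O(\delta^{\gamma/2})$:
\[
|Df_s(x)|=\delta\sqrt z,\qquad|Df_s^{N+1}(x)|=\delta D\sqrt z,\qquad
\frac{e^{S_{N+1}\phi(x)}}{\rho_s^{N+1}}=\frac{e^{S_{N+1}\phi(c)}}{\rho_0^{N+1}} .
\]
In \eqref{eq:b}, replace $H_s$ by $H_0(c)$ and $\chi_s$ by $\chi(\sqrt z)$.
The errors are controlled by Lemmas~\ref{lem:bind} and \ref{lem:H}(b). Next
use $m_s=\rho_s^{-N-1}\M_s^{N+1}m_s$, noting that $x\mapsto z$ is two-to-one.
We find that, with an error $\lesssim\delta^{2\alpha}(y+\delta^{\gamma/2})$,
the number $b(s)$ equals
\[
A_\xi\int_{z>0}z^{-\beta}\chi(\sqrt z)~dm_s(y_s+Rz).
\]
Since $\beta<\sigma'$, this integral is a uniformly bounded functional of
$m_s\in\B_{\sigma'}$. So replacing $m_s$ by $m_0$ costs
$CA_\xi\eps^{\kappa_0}\lesssim\delta^{2\alpha+\gamma/2}$. Now put $x=y+z$. The
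cutoffs $\chi(\sqrt z)$ and $\chi(\sqrt{x})$ agree for $z\le\frac12$, and
differ by $O(y)$ elsewhere. Hence
\[
|b(s)-G_\xi(y)|\lesssim\delta^{2\alpha}(y+\delta^{\gamma/2}).
\]
In particular $G_\xi(0)\lesssim\delta^{2\alpha}$.

Finally, $\log\rho_s=\log\hat\rho_s+b(s)+O(b(s)^2)$, with
$b(s)^2\lesssim\delta^{2\alpha+1}$. Since $\alpha<1$, the proof of
Theorem~\ref{thm:upper} shows that $\log\rho_s$ has oscillation
$\lesssim\delta^{2\alpha}$ on $[-\eps,\eps]$. The same is then true of the
polynomial in Lemma~\ref{lem:H}(a). Markov's inequality for this polynomial
gives $|\log\hat\rho_s-\log\hat\rho_0|\lesssim\delta^{2\alpha}(y+\delta)$,
which completes the proof.
\end{proof}

We now recover $\nu_\xi$ from $G_\xi$ by Abel's inversion formula. The
relevance of fractional integrals to the response of the acip was pointed out
in \cite{BS2}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We treat both statements together, by contradiction. If $P(s)$ is
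$C^{\alpha'}$ at $0$, let $\nu:=\nu_0$ and $G:=G_0$. If $\mu_s(\psi)$ is
$C^{\alpha'}$ at $0$, let $\nu$ and $G$ be the derivatives of $\nu_\xi$ and
$G_\xi$ at $\xi=0$. By Lemma~\ref{lem:xi}, the upper bounds in
Lemma~\ref{lem:G} may be differentiated at $\xi=0$. So may the bound
$\|G_\xi\|_{L^1[0,4]}\le C\nu_\xi([0,4])\lesssim\delta^{2\alpha}$. Since
$\eps^{\alpha'}\le\delta^{2\alpha+\gamma/2}$, in both cases we obtain
\begin{equation}\label{eq:lip}
|G(y)-G(0)|\lesssim\delta^{2\alpha}(y+\delta^{\gamma/2})\qquad
\text{for }0\le y\le\delta^\eta/C .
\end{equation}
We also have $|G(0)|+\|G\|_{L^1[0,\infty)}\lesssim\delta^{2\alpha}$, and
$|\nu([0,r])|\lesssim\delta^{2\alpha}r^d$ for $r\ge\delta^{1/2}$.

Abel's formula reads
$\nu([y,\infty))=\frac{\sin\pi\beta}\pi\int_0^\infty G(y+z)z^{\beta-1}dz$.
Put
\[
k_r(z):=z_+^{\beta-1}-2(z-r)_+^{\beta-1}+(z-2r)_+^{\beta-1},
\]
where $z_+^{\beta-1}$ is zero for $z\le0$. Then $\int k_r=0$,
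$\int|k_r|=Cr^\beta$ and $\int z|k_r|=Cr^{1+\beta}$. Also
$|k_r(z)|\le Cr^2z^{\beta-3}$ for $z\ge3r$. Taking a second difference in
Abel's formula gives
\[
2\nu([0,r])-\nu([0,2r])=\frac{\sin\pi\beta}\pi\int_0^\infty(G(z)-G(0))k_r(z)~dz .
\]
We use \eqref{eq:lip} for $z\le\delta^\eta/C$ and the $L^1$ bound beyond. For
$\delta^{\gamma/2}\le r\le\delta^\theta$, this gives
\[
\left|\frac{\nu([0,r])}r-\frac{\nu([0,2r])}{2r}\right|\lesssim\delta^{2\alpha}r^\beta .
\]
At scales $r\asymp\delta^{\gamma/2}$ we have
$|\nu([0,r])|/r\lesssim\delta^{2\alpha+2\theta}$, by the choice of $\theta$.
Summing over dyadic scales from there, we get
$|\nu([0,r])|\lesssim\delta^{2\alpha}r^{1+\beta}$ for $r=r_1:=\delta^\theta$
and for $r=r_2:=\delta^{2\theta}$. As $d<1+\beta$, Lemma~\ref{lem:G} now shows
that
\begin{equation}\label{eq:zero}
\frac{\nu([0,r_i])}{\nu_0([0,r_i])}\to0\quad\text{as }\delta\to0,\qquad i=1,2 .
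\end{equation}
In the case of the pressure this ratio is $1$, a contradiction.

In the case of $\mu_s(\psi)$, the ratio is
$\partial_\xi\log\nu_\xi([0,r_i])$ at $\xi=0$. Put $J_i:=[y_0,y_0+Rr_i]$.
Subtracting the two instances of \eqref{eq:zero} removes $A_\xi$ and leaves
\begin{equation}\label{eq:diff}
\partial_\xi\big|_{\xi=0}\big(\log m^\xi(J_2)-\log m^\xi(J_1)\big)\to0 .
\end{equation}
By Lemma~\ref{lem:bind}, there are
$k_i=\lambda^{-1}\log(1/|J_i|)+O(\eta\log(1/\delta))$ such that $f^{k_i}$ maps
$J_i$ with bounded distortion onto an interval of length $\approx1$. Write
$m^\xi(J_i)=\rho_0^{-k_i}m^\xi(\L_0^{k_i}\one_{J_i})$ and differentiate the
logarithm at $\xi=0$. There are three contributions.

The factor $\rho_0^{-k_i}$ contributes $-k_i\mu_0(\psi)$. The weight
$e^{\xi S_{k_i}\psi}$ contributes $k_i\bar\psi+o(\log(1/\delta))$, where
$\bar\psi$ is the limit of the Birkhoff averages along the critical orbit. It
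remains to bound $\partial_\xi\log m^\xi(p)$, where $p$ is
$\L_0^{k_i}\one_{J_i}$ at $\xi=0$, divided by its supremum. By negative
Schwarzian the variation of $p$ is at most $4$, and $m^0(p)\approx1$. For
complex $\xi$ near $0$, Proposition~\ref{prop:gap}(a) gives
\[
m^\xi(p)=\frac{(\rho^0/\rho^\xi)^k}{\ell^\xi(m^0)}\int p\,e^{\xi S_k\psi}dm^0
+O(e^{-\Delta k}),
\]
where $\rho^\xi$ and $\ell^\xi$ are the data for $(f,t,\xi\psi)$. By Cauchy's
estimate, $|\partial_\xi m^\xi(p)|\le Ck\,m^0(p)+Ce^{-\Delta k}$ at $\xi=0$.
Taking $k=C\eta\log(1/\delta)$ shows that the third contribution is
$O(\eta\log(1/\delta))$.

The expression in \eqref{eq:diff} therefore equals
\[
\left(\frac\theta\lambda\big(\bar\psi-\mu_0(\psi)\big)+O(\eta)\right)\log\frac1\delta ,
\]
with an implied constant independent of $\eta$. For small $\eta$ this is
unbounded, which contradicts \eqref{eq:diff}.
\end{proof}

\section{The transition in the quadratic family}\label{sec:quad}

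\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Avila and Moreira \cite{AM1,AM2} proved that almost every quadratic map
without an attracting cycle has the following properties. It is
Collet--Eckmann, its critical orbit is equidistributed for $\mu_\ac$, and
$\lambda(v)$ exists and equals $\lambda(\mu_\ac)$. If such a map is
non-renormalisable, it is conjugate to a tent map of slope greater than
$\sqrt2$, see \cite{MS}, so it belongs to $\F_e$. The quadratic family is
transversal at every Collet--Eckmann parameter \cite{Ts}.

Write $p(t):=P(f,t,0)$. This function is convex and continuous on $[0,1]$.
Since $h_{\mu_\ac}=\lambda$, we have $p(t)\ge(1-t)\lambda$, and $p(1)=0$ by
Ruelle's inequality. We claim that
\begin{equation}\label{eq:strict}
p(t)>(1-t)\lambda\qquad\text{for }0\le t<1 .
\end{equation}
If not, then $2\alpha(t)=2-t>1$, and by uniqueness $\mu_\ac$ is the
equilibrium state for this $t$. Proposition~\ref{prop:gap},
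\eqref{eq:dens} and Lemma~\ref{lem:bind} then give
\[
\mu_\ac(\chi_0)=\frac1{\rho_0^n\,m_0(u)}\int\chi_0\,\L_0^nu~dm_0
+O(\delta^{2\alpha+2})\lesssim\delta^{2-t}.
\]
But the density of $\mu_\ac$ is bounded below on $\Omega$ by \cite{Ke}, so
$\mu_\ac(\chi_0)\ge\delta/C$. This contradiction proves \eqref{eq:strict}. In
particular, the equilibrium state differs from $\mu_\ac$ for every $t<1$.

By \eqref{eq:strict}, $\alpha(t)>1-t/2$ for $t<1$. So $\alpha$ is a convex
function with $\alpha(0)>1$ and $\alpha(1)=\frac12$. It therefore takes the
value $1$ at exactly one point $t_c\in(0,1)$, with $\alpha>1$ on $[0,t_c)$ and
$\alpha<1$ on $(t_c,1]$. Part (a) now follows from Theorem~\ref{thm:upper},
and part (b) from Theorems~\ref{thm:upper} and \ref{thm:lower}.
\end{proof}

\begin{remark}
A renormalisable Collet--Eckmann quadratic map has a last renormalisation,
which extends to a transversal family. The same proof applies to that family
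at almost every such parameter, and describes the equilibrium states on the
smallest cycle of intervals. Our estimates lose an arbitrarily small power of
$|s|$, so they do not decide whether linear response holds at $t=t_c$ itself.
\end{remark}

\end{document}
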